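\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sol}{\mathbf{1}_{\mathrm{sol}}}
\newcommand{\wK}{\widetilde K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}[defn]{Problem}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}

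\begin{document}

\title[Flat tori with flux]{Flat tori with flux and Berry--Tabor type theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues $|m-\alpha|^2$, $m\in\Z^k$, of the standard flat torus with flux $\alpha$. When $1,\alpha_1,\dots,\alpha_k$ is a basis of a real number field, we prove that their $\ell$-level correlation is Poissonian as soon as $k\ge25(\ell-1)^2$. For individual flat tori, the Berry--Tabor conjecture had previously been confirmed only for the pair correlation. For each $k\ge3$ we also determine exactly which real fluxes have Poissonian pair correlation. Both theorems come from a weighted count of integer points near a hyperplane. The main new ingredient is a lower bound for the height of a rational subspace containing several such points, obtained by applying the subspace theorem to a Specht module.
\end{abstract}
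\maketitle

\tableofcontents

\section{Spectral correlations and flat tori}

\subsection{The Berry--Tabor conjecture}

Let $x_1\le x_2\le\cdots$ be real numbers with $x_j\sim j$. The usual way of comparing their local behaviour with that of independent random points is through correlations.

\begin{defn}\label{DefPoisson}
The \emph{$\ell$-level correlation} of $(x_j)$ is \emph{Poissonian} if, for every $f\in C_c(\R^{\ell-1})$,
$$
\lim_{N\to\infty}\frac1N\sum_{\substack{j_1,\dots,j_\ell\le N\\ \text{distinct}}}
f(x_{j_2}-x_{j_1},\dots,x_{j_\ell}-x_{j_1})=\int_{\R^{\ell-1}}f.
$$
The cases $\ell=2$ and $\ell=3$ are the \emph{pair} and the \emph{triple} correlation.
\end{defn}

Berry and Tabor \cite{BT77} conjectured that the normalized energy levels of a typical integrable system have the local statistics of a Poisson process. Flat tori are the standard test case, and the results about them are of two kinds.

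Results of the first kind involve an average over the torus. Sarnak \cite{Sar97} established Poissonian pair correlation for almost every two-dimensional flat torus. VanderKam \cite{Van00} treated the $\ell$-level correlation of almost every flat torus of dimension at least $2\ell$. More recently, Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} evaluated the triple correlation in dimension two on average, and Blomer and Li \cite{BL} studied higher correlations of random diagonal forms.

Results of the second kind apply to a given torus under an explicit diophantine condition. Eskin, Margulis and Mozes \cite{EMM05} obtained such a theorem in dimension two, and Lindenstrauss, Mohammadi and Wang \cite{LMW} made it effective. Kim, Marklof and Welsh \cite{KMW} have dealt with three-dimensional boxes. Tori with flux were treated by Marklof \cite{Mar02,Mar03} and by Margulis and Mohammadi \cite{MM11}. All these works use unipotent dynamics, and all concern the pair correlation. As far as we know, no individual flat torus, with or without flux, has been shown to have Poissonian triple correlation.

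\subsection{Correlations of higher order}

Fix $k\ge3$ and $\alpha\in\R^k$. The Laplacian on $\R^k/\Z^k$ with Aharonov--Bohm flux $\alpha$ has, up to the factor $4\pi^2$, the eigenvalues
$$
\lambda(m)=|m-\alpha|^2,\qquad m\in\Z^k,
$$
where $|\cdot|$ is the Euclidean norm. Let $V$ be the volume of the unit ball of $\R^k$, and list the numbers $V\lambda(m)^{k/2}$ with multiplicity as $x_1\le x_2\le\cdots$. Then $x_j\sim j$, and by the correlations of $\alpha$ we mean those of this sequence. Marklof \cite{Mar02} showed that the pair correlation is Poissonian when $1,\alpha_1,\dots,\alpha_k$ is a basis of a real number field. Our first theorem reaches correlations of any prescribed order for these fluxes.

\begin{thm}\label{Higher}
Let $\ell\ge2$ and $k\ge25(\ell-1)^2$. If $1,\alpha_1,\dots,\alpha_k$ is a basis of a real number field over $\Q$, then the $\ell$-level correlation of $\alpha$ is Poissonian.
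\end{thm}

For instance, the flux $\alpha_j=2^{j/(k+1)}$, $1\le j\le k$, has Poissonian triple correlation for every $k\ge100$. The theorem also pins down the distribution of consecutive gaps, up to an error that decays rapidly with the dimension.

\begin{cor}
Let $k\ge25$, let $\alpha$ be as in Theorem \ref{Higher}, and put $r=\lfloor\sqrt k/5\rfloor$. Then for every $t>0$
$$
\limsup_{N\to\infty}\left|\frac1N\#\{j\le N:x_{j+1}-x_j>t\}-e^{-t}\right|\le\frac{t^r}{r!}.
$$
\end{cor}

To see this, note that the spectrum is simple, and let $n_j$ be the number of terms in $(x_j,x_j+t]$. By Theorem \ref{Higher}, the mean of $\binom{n_j}{i}$ tends to $t^i/i!$ for $i\le r$. The Bonferroni inequalities then place every limit point of the proportion between the Taylor polynomials of $e^{-t}$ of degrees $r-1$ and $r$. The number $e^{-t}$ lies between them as well.

\begin{rem}
The dimension in Theorem \ref{Higher} grows with $\ell$, so we do not obtain the full conjecture for any single torus. Our argument also gives no rate of convergence.
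\end{rem}

\section{Fluxes with Poissonian pair correlation}

\subsection{Diophantine conditions}

Write $\|y\|$ for the distance from $y\in\R^k$ to $\Z^k$. In its general form, Marklof's theorem \cite{Mar02} gives Poissonian pair correlation when $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\Q$ and $\|q\alpha\|\gg q^{-\sigma}$ for some $\sigma<1/(k-2)$. He also gave counterexamples with $\sigma=1/(k-2)$. This does not decide which fluxes at the critical exponent are Poissonian, nor what happens on rational hyperplanes.

The answer involves approximation by rational affine subspaces $\cA\subset\R^k$ of codimension two. Let $\Lambda_\cA$ be the rank two lattice of integer vectors orthogonal to the direction of $\cA$, and put
$$
\Lambda'_\cA=\{h\in\Lambda_\cA:h\cdot x\in\Z\text{ for }x\in\cA\}.
$$
The quotient $\Lambda_\cA/\Lambda'_\cA$ embeds in $\Q/\Z$, so it is cyclic, of order $b$ say.

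\begin{defn}
The \emph{weight} of $\cA$ is
$$
\fh(\cA)=b\det\Lambda_\cA\prod_{p\mid b}\Big(1+\frac1p\Big).
$$
\end{defn}

\subsection{The classification}

\begin{thm}\label{Pair}
Let $k\ge3$ and $\alpha\in\R^k$. The pair correlation of $\alpha$ is Poissonian if and only if the following three conditions hold.
\begin{enumerate}[(a)]
\item $q^{1/(k-2)}\|q\alpha\|\to\infty$ as $q\to\infty$ through the integers.
\item For every $\varepsilon>0$ one has $\dist(\alpha,\cA)\gg_\varepsilon e^{-\varepsilon\fh(\cA)}$, uniformly over rational affine subspaces $\cA$ of codimension two.
\item The eigenvalues $\lambda(m)$ are distinct.
\end{enumerate}
\end{thm}

By \eqref{Difference} below, (c) fails exactly when there is a primitive $h\in\Z^k$ such that $2h\cdot\alpha$ is an integer congruent to $0$ or $|h|^2$ modulo $2$. For algebraic fluxes the whole criterion becomes a matter of linear algebra.

\begin{cor}
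An algebraic flux has Poissonian pair correlation if and only if its eigenvalues are distinct and $1,\alpha_1,\dots,\alpha_k$ span a space of dimension at least $k$ over $\Q$.
\end{cor}

Indeed, if the dimension is less than $k$, then $\alpha$ lies on some $\cA$ and (b) fails. Otherwise (b) follows from Liouville's inequality, and (a) from Schmidt's bound $\|q\alpha\|\gg_\varepsilon q^{-1/(k-1)-\varepsilon}$ \cite[Chapter VI]{Sch80}. Thus $(\sqrt2,\sqrt3,\frac13)$ is Poissonian, while $(\sqrt2,\sqrt3,\frac12)$ is not.

\section{Counting integer points near a hyperplane}

\subsection{Main counting results}\label{Counting}

For $z=(h,l)\in\Z^k\times\Z$ and a large parameter $T$, set
$$
\xi(z)=l-2h\cdot\alpha,\qquad |z|_T=\max\{|h|,\,T^{k-1}|\xi(z)|\}.
$$
Differences of eigenvalues are values of the linear form $\xi$, because
\begin{equation}\label{Difference}
\lambda(m+h)-\lambda(m)=\xi(h,\,2m\cdot h+|h|^2).
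\end{equation}
Let $1\le\nu_1\le\dots\le\nu_{k+1}$ be the successive minima of $\Z^{k+1}$ for the norm $|\cdot|_T$. Minkowski's second theorem gives $\nu_1\cdots\nu_{k+1}\asymp T^{k-1}$. Given $C\ge1$, let
$$
\cB=\{z\in\Z^{k+1}:|z|_T\le CT\}.
$$

Let $1\le r<k$, $W\in C^1_c(\R^k)$ and $F\in C_c(\R^r)$. We shall study
$$
S_T=T^{-k}\sum_{m\in\Z^k}\ \sum_{h_1,\dots,h_r}W\Big(\frac mT\Big)\,
F\Big(\big(T^{k-2}(\lambda(m+h_i)-\lambda(m))\big)_{i\le r}\Big),
$$
where the $h_i\in\Z^k$ are distinct and nonzero. The Poisson model predicts that
\begin{equation}\label{Prediction}
\lim_{T\to\infty}S_T=\int W\rho^r\int F,\qquad \rho(x)=\tfrac k2V|x|^{k-2}.
\end{equation}
Implied constants may depend on $k,\alpha,W,F$ and $C$. If $C$ is large enough, then \eqref{Difference} yields
\begin{equation}\label{Regroup}
S_T=T^{-k}\sum_{z_1,\dots,z_r\in\cB}F\big((T^{k-2}\xi(z_i))_{i\le r}\big)\,\cN(z_1,\dots,z_r).
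\end{equation}
Here $z_i=(h_i,l_i)$, the $h_i$ are again distinct and nonzero, and $\cN$ is the sum of $W(m/T)$ over the solutions $m\in\Z^k$ of the \emph{linear} system
\begin{equation}\label{System}
2m\cdot h_i=l_i-|h_i|^2\qquad(1\le i\le r).
\end{equation}
Let $\sol$ be the indicator function of the solubility of this system in integers.

The height $H(U)$ of a rational subspace $U$ is the covolume of its lattice of integer points. Call $(z_1,\dots,z_r)$ \emph{regular} if $h_1,\dots,h_r$ are linearly independent. In that case, let $\Lambda$ be the lattice of integer points in their span, let $\Delta$ be the least height of an $(r+1)$-dimensional subspace of $\Q^k$ containing them, and put
$$
D=\frac{2^r|h_1\wedge\dots\wedge h_r|}{\det\Lambda},\qquad
Y=\frac{T^r}{\det\Lambda},\qquad
Z=\frac{\det\Lambda}{T\Delta}.
$$
Note that $D$ is the index in $\Z^r$ of the image of the map $m\mapsto(2m\cdot h_i)_i$. We write $\E$ for $T^{-2r}$ times the sum over the regular tuples in $\cB^r$, and $\PP$ for the corresponding measure.

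\begin{thm}\label{Asymptotic}
Suppose that the following hold for every fixed $C$, as $T\to\infty$.
\begin{enumerate}[{\rm(H1)}]
\item $\nu_{k+1}=o(T)$.
\item $Z\ll1$ on regular tuples in $\cB^r$, and $\PP(Z>\varepsilon)\to0$ for every $\varepsilon>0$.
\item $\lim_{A\to\infty}\limsup_T\PP(D>A)=0$.
\item $\lim_{A\to\infty}\limsup_T\E[\sol Y\one_{Y>A}]=0$.
\end{enumerate}
Then the contribution of the regular tuples to \eqref{Regroup} tends to $\int W\rho^r\int F$.
\end{thm}

When $r=1$, these hypotheses can be checked by the geometry of numbers. When $r\ge2$, we have to exclude that several points of $\cB$ lie in a subspace of abnormally small height. For this we use the algebraic nature of $\alpha$.

\begin{thm}\label{Height}
Let $k\ge25r^2$, let $1,\alpha_1,\dots,\alpha_k$ be a basis of a real number field, and let $T\ge T_0(\alpha,C)$. If $1\le s\le r$ and $z_1,\dots,z_s\in\cB$ are linearly independent, then every subspace $U\subset\Q^{k+1}$ of dimension at most $s+2$ that contains them satisfies
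$$
H(U)\ge T^{s-4/5}.
$$
\end{thm}

We use two standard facts about a lattice with successive minima $\mu_1\le\dots\le\mu_d$; see \cite{BHW93} and \cite[Chapter VIII]{Cas59}. First, the number of its points of norm at most $X$ is
\begin{equation}\label{LatticeCount}
\asymp_d\prod_{j\le d}\max\{1,X/\mu_j\}.
\end{equation}
Second, for the Euclidean norm, it has a fundamental cell of diameter $\ll_d\mu_d$, and $1/\mu_d$ is comparable to the first minimum of the dual lattice.

\subsection{The asymptotic formula}

We prove Theorem \ref{Asymptotic}. The points $(h/T,T^{k-2}\xi(z))$ form a lattice in $\R^{k+1}$ of covolume $T^{-2}$, whose last minimum tends to zero by (H1). Hence, if $\Phi$ is compactly supported and Riemann integrable, and $z$ runs over a fixed residue class modulo $q$, then
\begin{equation}\label{Equi}
T^{-2}\sum_z\Phi\big(h/T,\,T^{k-2}\xi(z)\big)\longrightarrow q^{-k-1}\int\Phi.
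\end{equation}
In particular, the total mass of $\PP$ tends to a positive constant.

\subsubsection{Solving the linear system}
For linearly independent $y_1,\dots,y_r\in\R^k$ and $\beta\in\R^r$, define
$$
J(y,\beta)=\frac1{2^r|y_1\wedge\dots\wedge y_r|}\int_{\{x\,:\,2x\cdot y_i+|y_i|^2=\beta_i\text{ for all }i\}}W.
$$
Take a regular tuple, and put $y_i=h_i/T$ and $\beta_i=l_i/T^2=O(1/T)$. The solutions of \eqref{System}, if there are any, form a coset of $\Z^k\cap\Lambda^\perp$. This lattice has covolume $\det\Lambda$. Its dual is the orthogonal projection of $\Z^k$ onto $\Lambda^\perp$, whose first minimum is $\Delta/\det\Lambda$. So it has a fundamental cell of diameter $\ll TZ$. Comparing the sum $\cN$ with an integral, we find that whenever $Z\ll1$,
\begin{equation}\label{Fibre}
\cN=T^{k-2r}\,\sol\,\big(DJ(y,\beta)+O(YZ)\big),\qquad DJ(y,\beta)\ll Y.
\end{equation}
By (H2) and (H4) we have $\E[\sol YZ]\to0$. It remains to evaluate $\E[\sol DJF]$.

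Let $\chi_A(y)\in[0,1]$ be continuous, equal to $1$ when $|y_1\wedge\dots\wedge y_r|\ge1/A$ and to $0$ when $|y_1\wedge\dots\wedge y_r|\le1/(2A)$. Since $1\le D=2^r|y_1\wedge\dots\wedge y_r|\,Y$, each of the conditions $D>A$ and $\chi_A\ne1$ forces $Y\gg A$. By (H4), it therefore suffices to evaluate
\begin{equation}\label{Truncated}
\E[\sol D\one_{D\le A}\,\chi_AJF]
\end{equation}
as first $T\to\infty$ and then $A\to\infty$.

\subsubsection{The arithmetic factor}
Let $A'$ be a large integer and $q=A'!$. Let $D_q\le D$ be the index of the image of $m\mapsto(2m\cdot h_i)_i$ in $(\Z/q\Z)^r$. Put $a_q=D_q\one_{D_q\le A}$ if \eqref{System} is soluble modulo $q$, and $a_q=0$ otherwise.

If $D\le A'$, then the image in $\Z^r$ contains $q\Z^r$, and so $a_q=\sol D\one_{D\le A}$. Substituting $a_q$ in \eqref{Truncated} thus costs $O_A(\PP(D>A'))$. As $a_q$ is periodic, \eqref{Equi} gives
$$
\E[a_q\chi_AJF]\longrightarrow\bar a_q\int F\int\chi_A(y)J(y,0)\,dy,
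$$
where $\bar a_q$ is the mean of $a_q$ over all residue classes.

For fixed $h_1,\dots,h_r$, the congruences are soluble for a proportion $1/D_q$ of the vectors $(l_i)$. So $\bar a_q$ is the proportion of residue classes with $D_q\le A$, and \eqref{Equi} shows that
$$
0\le1-\bar a_q\ll\limsup_T\PP(D>A).
$$
By (H3), both errors disappear on letting $A'\to\infty$ and then $A\to\infty$.

\subsubsection{The archimedean factor}
The continuous function $\beta\mapsto\int\chi_A(y)J(y,\beta)\,dy$ is the density of the image of $W(x)\chi_A(y)\,dx\,dy$ under the map $(x,y)\mapsto(|x+y_i|^2-|x|^2)_i$. Computing this density with polar coordinates for each $x+y_i$, we obtain
$$
\int\chi_A(y)J(y,0)\,dy=\int W(x)\Big(\frac{|x|^{k-2}}2\Big)^r\int_{(S^{k-1})^r}\chi_A\big((|x|\omega_i-x)_i\big)\,d\omega\,dx.
$$
The vectors $|x|\omega_i-x$ are linearly independent almost everywhere, and $S^{k-1}$ has area $kV$. Hence the right side tends to $\int W\rho^r$ as $A\to\infty$. This proves Theorem \ref{Asymptotic}.

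\subsection{The height bound}

\subsubsection{Three lemmata}
We need Schmidt's subspace theorem over a number field, in the following form \cite[\S7.2]{BG06}.

\begin{lem}\label{Subspace}
Let $\wK$ be a number field, $d\ge2$ and $\varepsilon>0$. For each embedding $g:\wK\to\C$, let $L_{g,1},\dots,L_{g,d}$ be independent linear forms in $d$ variables over $\wK$, with the same forms for complex conjugate embeddings. Then the nonzero $x\in\mathcal O_{\wK}^d$ with
$$
\prod_g\prod_{j\le d}|g(L_{g,j}(x))|\le\big(\max_{g,j}|g(x_j)|\big)^{-\varepsilon}
$$
lie in finitely many proper subspaces of $\wK^d$.
\end{lem}

The second lemma is the base packing theorem of Edmonds \cite{Edm65}.

\begin{lem}\label{Edmonds}
A matroid on a finite set $\Sigma$ has $t$ disjoint bases if $\#(\Sigma\setminus\Sigma')\ge t(\rk\Sigma-\rk\Sigma')$ for all $\Sigma'\subset\Sigma$.
\end{lem}

We shall apply Lemma \ref{Subspace} to long products of minors. The use of auxiliary products of units in the subspace theorem is familiar from the work of Corvaja and Zannier; see for example \cite{CZ05}. To dispose of the exceptional subspaces we use semistability, in the manner of Faltings and W\"ustholz \cite{FW94}. In our case it comes from the symmetric group.

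Let $s\ge1$, $u\ge2$ and $v=us+2$, and let $X$ be a $v\times(s+2)$ matrix of indeterminates. Consider the partitions $\pi$ of its set of rows into one \emph{long} block $I$ of size $s+2$ and $u-1$ \emph{short} blocks $I_1,\dots,I_{u-1}$ of size $s$. Define, up to sign,
$$
P_\pi=\det(X_{ij})_{i\in I,\,j\le s+2}\ \prod_{a=1}^{u-1}\det(X_{ij})_{i\in I_a,\,j\le s}.
$$
Over a field of characteristic zero, let $M$ be the span of all the $P_\pi$, and let $M_i$ be the span of those for which row $i$ lies in a short block.

\begin{lem}\label{Specht}
For every subspace $R\subset M$,
$$
\sum_{i=1}^v\dim\big((M_i+R)/R\big)\ge\Big(us-\frac{2s}{u+1}\Big)\dim(M/R).
$$
\end{lem}

\begin{proof}
We use the irreducibility of Specht modules in characteristic zero, the standard basis theorem and the hook length formula \cite[\S\S4, 8, 20]{Jam78}. Identify a tabloid with the monomial $\prod_iX_{i,j(i)}$, where $j(i)$ is the row of the tabloid containing $i$. Then the $P_\pi$ are the polytabloids of shape $\mu=(u^s,1,1)$, the blocks being the columns of the tableau. So $M$ is an irreducible representation of the symmetric group $\mathfrak S_v$. Its dimension is the number $f^\mu$ of standard tableaux.

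The group permutes the $M_i$ transitively. The standard tableaux in which $v$ is not in the first column give independent elements of $M_v$. Hence $\dim M_i\ge f^\mu-f^{\mu'}$, where $\mu'=(u^s,1)$. The hook lengths of $\mu$ and $\mu'$ differ only in the first column, and therefore
$$
\frac{vf^{\mu'}}{f^\mu}=2\prod_{j=1}^s\frac{u+s+2-j}{u+s+1-j}=2+\frac{2s}{u+1}.
$$
Thus $\kappa:=\sum_i\dim M_i/\dim M\ge us-2s/(u+1)$.

The function $\phi(R)=\sum_i\dim(R\cap M_i)-\kappa\dim R$ satisfies
$$
\phi(R+R')+\phi(R\cap R')\ge\phi(R)+\phi(R').
$$
So a sum of two maximizers of $\phi$ is a maximizer, and there is a largest one. It is $\mathfrak S_v$-invariant, hence equal to $0$ or $M$. As $\phi(0)=\phi(M)=0$, we conclude that $\phi\le0$. The sum in the lemma equals $\kappa\dim(M/R)-\phi(R)$, and the claim follows.
\end{proof}

\subsubsection{Proof of Theorem \ref{Height}}\label{ProofHeight}
Let $K\subset\R$ be the number field, $n=k+1$ its degree, and $\wK\subset\C$ its Galois closure, with group $G$. Let $\Sigma$ be the set of embeddings of $K$ in $\C$, and $\sigma_0\in\Sigma$ the inclusion. The form $\xi$ identifies $\Q^n$ with $K$, and $\Z^n$ with a full module $\fM$. For $z\in\cB$ we have
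\begin{equation}\label{Conjugates}
|\sigma\xi(z)|\ll T\quad(\sigma\in\Sigma),\qquad|\sigma_0\xi(z)|\ll T\cdot T^{-(n-2)}.
\end{equation}

Suppose that the theorem fails along a sequence $T\to\infty$, with $s$ fixed. Adjoining a standard basis vector to $U$ does not increase its height, so we may assume that $\dim U=s+2$. Put $\xi_j=\xi(z_j)$ for $j\le s$. Complete these to a basis $\xi_1,\dots,\xi_{s+2}$ of $\xi(U)$, scaled so that $\xi_1\wedge\dots\wedge\xi_{s+2}$ is the exterior product of a $\Z$-basis of $\xi(U)\cap\fM$. Then the maximal minors of the matrix $(\sigma\xi_j)_{\sigma\in\Sigma,\,j\le s+2}$ are $O(H(U))$ and have bounded denominators. At least one of them is nonzero, say the one with row set $I$.

\emph{Choice of rows.} The vectors $(\sigma\xi_1,\dots,\sigma\xi_s)$ define a matroid of rank $s$ on $\Sigma$, on which $G$ acts transitively by automorphisms. If $I'$ is a basis and $\Sigma'\subset\Sigma$, then each $gI'$ has at least $s-\rk\Sigma'$ elements outside $\Sigma'$. Averaging over $g\in G$ gives
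$$
\#(\Sigma\setminus\Sigma')\ge\frac ns(s-\rk\Sigma').
$$
By Lemma \ref{Edmonds} there are $25r$ disjoint bases, and at most $s+2$ of them meet $I$. Set $u=5r$, and choose $u-1$ of them that avoid $I$. Together with $I$ they form a partition $\pi_0$ of a set $\Omega\subset\Sigma$ of size $us+2$. Passing to a subsequence, we may assume that $\Omega$ and $\pi_0$ are fixed. The matrices $X_T=(\sigma\xi_j)_{\sigma\in\Omega,\,j\le s+2}$ then satisfy $P_{\pi_0}(X_T)\ne0$.

\emph{Choice of coordinates.} Form $M$ over $\wK$. Among the subspaces of $M$ that vanish at $X_T$ for infinitely many terms of the sequence, choose a maximal one, $R$, and keep only those terms. Then $R\ne M$, and
\begin{equation}\label{Maximal}
\text{no }P\in M\setminus R\text{ vanishes at }X_T\text{ for infinitely many }T.
\end{equation}
Let $d=\dim(M/R)$, and pick $P_{\pi_1},\dots,P_{\pi_d}$ forming a basis of $M/R$. For a suitable fixed positive integer $a$, the vector $x_T=(aP_{\pi_j}(X_T))_{j\le d}$ lies in $\mathcal O_{\wK}^d$. Every $P_\pi(X_T)$ is a fixed linear form in $x_T$. In particular $x_T\ne0$. The conjugates of its coordinates are at most $T^{O(1)}$.

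\emph{Choice of forms.} Let $g\in G$ and $\tau=g^{-1}\sigma_0$. By \eqref{Conjugates},
$$
|g(P_\pi(X_T))|\ll H(U)\,T^{(u-1)s}\le T^{us-4/5}.
$$
If $\tau$ lies in a short block of $\pi$, this improves by a factor $T^{-(n-2)}$. Put $d_\tau=\dim((M_\tau+R)/R)$ for $\tau\in\Omega$, and $d_\tau=0$ otherwise. Choose a basis of $M/R$ consisting of polynomials $P_\pi$, of which $d_\tau$ have $\tau$ in a short block. Let $L_{g,1},\dots,L_{g,d}$ be the corresponding linear forms. We make this choice depend only on $\tau$. As $\sigma_0$ is real, it is then the same for $g$ and $\bar g$.

Each $\tau\in\Sigma$ arises from $\#G/n$ elements $g$. Lemma \ref{Specht} therefore gives
$$
\prod_{g\in G}\prod_{j\le d}|g(L_{g,j}(x_T))|\ll T^{\vartheta d\,\#G},
$$
where
$$
\vartheta=us-\frac45-\frac{n-2}n\Big(us-\frac{2s}{u+1}\Big)<-\frac45+\frac{2us}n+\frac{2s}{u+1}<0,
$$
because $s\le r$, $u=5r$ and $n>25r^2$. If $d=1$, the product is a fixed positive multiple of the absolute norm of a nonzero algebraic integer, so this is impossible. If $d\ge2$, Lemma \ref{Subspace} places infinitely many $x_T$ in one hyperplane, contrary to \eqref{Maximal}. This proves Theorem \ref{Height}.

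\section{Correlations on tori with flux}

\subsection{Reduction to smooth sums}

The following rescaling is standard; compare \cite[\S2]{Mar02}.

\begin{lem}\label{Rescale}
The $(r+1)$-level correlation of $\alpha$ is Poissonian if and only if \eqref{Prediction} holds for all $F$ and all radial $W$ supported away from the origin.
\end{lem}

\begin{proof}
Since $x_j\sim j$, Definition \ref{DefPoisson} is equivalent to the vague convergence of
$$
\frac1N\sum_{j_0,\dots,j_r\text{ distinct}}\delta_{(x_{j_0}/N,\;x_{j_1}-x_{j_0},\;\dots,\;x_{j_r}-x_{j_0})}
$$
to Lebesgue measure on $(0,\infty)\times\R^r$. One direction follows by taking differences, and the other by summing over dyadic ranges of $x_{j_0}$. Take $N=T^k$. Let $m/T$ lie in a compact subset of $\R^k\setminus\{0\}$. Then $V\lambda(m)^{k/2}/N=V|m/T|^k+o(1)$, and
$$
V\lambda(m')^{k/2}-V\lambda(m)^{k/2}=\big(\rho(m/T)+o(1)\big)\,T^{k-2}\big(\lambda(m')-\lambda(m)\big)
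$$
whenever either difference, so scaled, is bounded. This change of variables turns the above convergence into \eqref{Prediction}.
\end{proof}

\subsection{The algebraic aspect}

\subsubsection{A moment estimate}

\begin{lem}\label{Moment}
Let $\Gamma\subset\R^d$ be a lattice, $d\ge2$, and let $\varpi:\R^n\to\R^d$ be linear with $\varpi(\Z^n)=\Gamma$. Suppose that the image of the unit ball lies between two centred balls of radii $\asymp1$. For $c\in\Z^n$ with $\varpi(c)\ne0$, let $\gamma(c)$ be the length of the primitive vector of $\Gamma$ in the direction of $\varpi(c)$. Then for $L,Q\ge2$ and $0<p<(d-1)/2$,
$$
L^{-n}\sum_{\substack{|c|\ll L,\ \varpi(c)\ne0\\ L/\gamma(c)\le Q}}\Big(\frac L{\gamma(c)}\Big)^p\ll1+Q^{p+1}L^{-d}.
$$
\end{lem}

\begin{proof}
Let $1\le A\le Q$. We count the $c$ in the sum with $L/\gamma(c)\ge A$. Write $|\varpi(c)|=g\gamma(c)$, so that $g\ll Q$ is a positive integer. If $g\le\sqrt A$, then $|\varpi(c)|\le L/\sqrt A$. A comparison of volumes bounds the number of such $c$ by $O(L^n(A^{-1/2}+L^{-1})^d)$.

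For a given $g>\sqrt A$, the point $c$ lies in $\Z^n\cap\varpi^{-1}(g\Gamma)$. This lattice has index $g^d$ and contains $g\Z^n$. So its minima are $g^{\theta_1},\dots,g^{\theta_n}$, with $0\le\theta_j\le1$ and $\sum\theta_j\ge d$. By \eqref{LatticeCount}, the number of its points with $|c|\ll L$ is $O(L^ng^{-d})$ if $g\le L$, and $O(\prod_jL^{1-\theta_j})=O(L^{n-d})$ if $g>L$.

Altogether there are $O(L^n(A^{(1-d)/2}+QL^{-d}))$ points with $L/\gamma(c)\ge A$. Summing over dyadic $A$ completes the proof.
\end{proof}

\subsubsection{Proof of Theorem \ref{Higher}: regular tuples}
Put $r=\ell-1$ and $L=T^{2/n}$, and keep the notation of \S\ref{ProofHeight}. As is classical in approximation to bases of number fields (see \cite{Pec61}), we describe $\cB$ by means of a unit. Dirichlet's unit theorem, for the ring of multipliers of $\fM$, provides a unit $\zeta$ with $\zeta\fM=\fM$ and
$$
|\sigma_0\zeta|\asymp T^{2-k}/L,\qquad|\sigma\zeta|\asymp T/L\quad(\sigma\ne\sigma_0).
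$$
Define an automorphism $z\mapsto c(z)$ of $\Z^n$ by $\xi(c(z))=\xi(z)/\zeta$. The norm $|z|_T$ is comparable to the largest of $T^{k-1}|\sigma_0\xi(z)|$ and the other $|\sigma\xi(z)|$. Hence, on all of $\R^n$,
\begin{equation}\label{Round}
|z|_T\asymp(T/L)\,|c(z)|.
\end{equation}
This gives (H1), and shows that $|c(z)|\ll L$ on $\cB$.

Let $z_1,\dots,z_s\in\cB$ be linearly independent, with $s\le r$. If their span contained $(0,1)$, it would be spanned by $(0,1)$ and $s-1$ of the $z_i$. It would then have height $O(T^{s-1})$, contrary to Theorem \ref{Height}. So $(z_1,\dots,z_s)$ is regular. For $U'\subset\Q^k$ we have $H(U'\times\Q)=H(U')$. Applying Theorem \ref{Height} to such products, we see that the quantities attached to this $s$-tuple satisfy
\begin{equation}\label{Sizes}
T^{s-4/5}\le\det\Lambda\ll T^s,\qquad\Delta\ge T^{s-4/5},\qquad Z\ll T^{-1/5}.
\end{equation}
In particular, (H2) holds.

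Next we claim that, for $s$-tuples,
\begin{equation}\label{YMoment}
\E[Y^{5/4}]\ll1.
\end{equation}
Let $\Lambda_i$ be the lattice attached to $(z_1,\dots,z_i)$, with $\det\Lambda_0=1$. Then $Y=Y_1\cdots Y_s$, where $Y_i=T\det\Lambda_{i-1}/\det\Lambda_i$, and $Y_i\ll T^{4/5}$ by \eqref{Sizes}. Fix $z_1,\dots,z_{i-1}$. For $z=(h,l)$, let $\varpi(c(z))$ be the orthogonal projection of $(L/T)h$ onto $\Lambda_{i-1}^\perp$. By \eqref{Round}, this map satisfies the hypothesis of Lemma \ref{Moment} with $d=n-i$, and $Y_i=L/\gamma(c(z_i))$. As $L^n=T^2$ and $L^d\ge T^{48/25}$, the lemma gives
$$
T^{-2}\sum_{z_i}Y_i^{5/4}\ll1+T^{9/5-48/25}\ll1.
$$
Summing over $z_s,\dots,z_1$ in turn proves \eqref{YMoment}. Since $D\ll Y$, both (H3) and (H4) follow, and Theorem \ref{Asymptotic} applies.

\subsubsection{Proof of Theorem \ref{Higher}: irregular tuples}
By the above, an irregular tuple in \eqref{Regroup} is linearly dependent. After reordering, $(z_1,\dots,z_s)$ is regular for some $1\le s<r$, and the other $z_j$ lie in its span. From now on $\E$, $\PP$ and $Y$ refer to $s$-tuples.

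Let $H_i\ge1$ be the height of the span of $c(z_1),\dots,c(z_i)$, with $H_0=1$, and put $Y'=L^s/H_s$. By \eqref{LatticeCount} and \eqref{Round}, the span of $z_1,\dots,z_s$ contains $O(Y')$ points of $\cB$. The factors $LH_{i-1}/H_i$ of $Y'$ are $O(L^r)$. Apply Lemma \ref{Moment} to each of them, with $p=6r$, with $Q\asymp L^r$, and with $\varpi$ the orthogonal projection along $c(z_1),\dots,c(z_{i-1})$. Here $d=n-i+1>24r^2$, which exceeds both $2p+1$ and $r(p+1)$. We obtain
\begin{equation}\label{YPrime}
\E[(Y')^{6r}]\ll1.
\end{equation}

Write $z_r=\sum_{i\le s}t_iz_i$. As the $h_j$ are distinct and nonzero, $t=(t_i)$ is neither zero nor a standard basis vector. If \eqref{System} is soluble, then comparing its last equation with the first $s$ gives
\begin{equation}\label{Cospherical}
\Big|\sum_{i\le s}t_ih_i\Big|^2=\sum_{i\le s}t_i|h_i|^2.
\end{equation}
For such $t$, this is a nontrivial homogeneous equation in $h_1,\dots,h_s$. Let $\mathcal E$ be the set of $s$-tuples satisfying \eqref{Cospherical} for some such $t$ with $\sum t_iz_i\in\cB$.

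If $Y'\le A$, then Cramer's rule in the coordinates $c(z)$ expresses each $t_i$ as a quotient of integers of size $O(A)$. This leaves finitely many $t$, independently of $T$. For each of them, \eqref{Cospherical} has measure $o(1)$ by \eqref{Equi}. Together with \eqref{YPrime}, this shows that $\PP(\mathcal E)\to0$.

Finally, we keep only the first $s$ equations of \eqref{System} and apply \eqref{Fibre} to them. By H\"older's inequality, the irregular tuples of rank $s$ contribute
$$
\ll\E[Y(Y')^r\one_{\mathcal E}]\le\E[Y^{5/4}]^{4/5}\,\E[(Y')^{6r}]^{1/6}\,\PP(\mathcal E)^{1/30}=o(1).
$$
Thus \eqref{Prediction} holds, and Theorem \ref{Higher} follows from Lemma \ref{Rescale}.

\subsection{The sufficiency aspect}

\subsubsection{Primitive vectors in a plane}
The next lemma explains the definition of the weight.

\begin{lem}\label{Primitive}
Let $\cA$ be a rational affine subspace of codimension two, and let $X\ge\fh=\fh(\cA)$. Then
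$$
\sum_{\substack{h\in\Lambda'_\cA\text{ primitive in }\Z^k\\ \fh<|h|\le X}}\frac1{|h|^2}=\frac{12}{\pi\fh}\log\frac X\fh+O\Big(\frac{\log2\fh}\fh\Big).
$$
\end{lem}

\begin{proof}
The lattice $\{h\in\Lambda_\cA:gh\in\Lambda'_\cA\}$ has index $b/(b,g)$ in $\Lambda_\cA$, and its first minimum is at least $1$. By M\"obius inversion, the number of primitive $h\in\Lambda'_\cA$ with $|h|\le X$ is therefore
$$
\sum_{g\le X}\mu(g)\Big(\frac{\pi X^2(b,g)}{g^2b\det\Lambda_\cA}+O\Big(\frac Xg\Big)\Big)=\frac{6X^2}{\pi\fh}+O(X\log2X).
$$
Partial summation gives the result.
\end{proof}

\subsubsection{The successive minima}
Assume (a), (b) and (c) of Theorem \ref{Pair}, and let $r=1$. Every term of \eqref{Regroup} is now regular, so it is enough to verify (H1)--(H4).

The lattice dual to $\{(h/T,T^{k-2}\xi(z))\}$ consists of the vectors $(T(w+2q\alpha),\,qT^{2-k})$ with $(w,q)\in\Z^k\times\Z$. By (a), its first minimum tends to infinity. This is (H1).

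Write $h=gh'$ with $g\ge1$ and $h'$ primitive. Then
$$
D=2g,\qquad Y=T/|h'|,\qquad Z\le C/\Delta.
$$
If $Z>\varepsilon$, then $h$ lies in one of finitely many rational planes. As $k\ge3$, (H2) follows from \eqref{Equi}.

Let $\mathfrak n(X)=\#\{z:|z|_T\le X\}$. By (H1) we have $\nu_1\cdots\nu_j\gg T^{j-2}$. So for $X\ll T$, the estimate \eqref{LatticeCount} gives
\begin{equation}\label{BallCount}
\mathfrak n(X)\ll
\begin{cases}
1+X&\text{if }X<\nu_2,\\
X^2/(\nu_1\nu_2)&\text{if }\nu_2\le X\le\nu_3,\\
X^3/T&\text{if }X\ge\nu_3.
\end{cases}
\end{equation}

Call $T$ \emph{exceptional} if $\nu_1\nu_2\le(\log T)^2$. For large exceptional $T$, take independent $z_1,z_2$ attaining $\nu_1,\nu_2$. Then
\begin{equation}\label{Wedge}
|\xi(z_1)h_2-\xi(z_2)h_1|\le2\nu_1\nu_2T^{1-k}\le1/T.
\end{equation}
If $h_1,h_2$ were dependent, the vector on the left would be the nonzero integer vector $l_1h_2-l_2h_1$. So they are independent, and
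$$
\cA=\{x:h_1\cdot x=l_1,\ h_2\cdot x=l_2\}
$$
has codimension two. The distance from $2\alpha$ to $\cA$ is the left side of \eqref{Wedge} divided by $|h_1\wedge h_2|$. The weight of $\frac12\cA$ is comparable to $\fh=\fh(\cA)$, so (b) implies that
\begin{equation}\label{LogSmall}
\log T=o(\fh).
\end{equation}
Moreover $h_1,h_2\in\Lambda'_\cA$, whence $\nu_1\nu_2\ge b\det\Lambda_\cA\ge\sqrt\fh$. Consequently, for all large $T$, exceptional or not,
\begin{equation}\label{TwoMinima}
\nu_1\nu_2\ge\sqrt{\log T}.
\end{equation}

\subsubsection{Verification of (H3)}
For a prime $p\le CT$, the points of $\cB$ with $p\mid h$ fall into $p$ cosets of $p\Z^{k+1}$. Each coset contains at most $\mathfrak n(2CT/p)$ of them. By \eqref{BallCount} and \eqref{TwoMinima}, the measure of the set where $g$ has a prime factor larger than $A$ is
$$
\ll\sum_{A<p\le CT}\Big(\frac1T+\frac1{p\nu_1\nu_2}+\frac1{p^2}\Big)\ll\frac1A+o(1).
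$$
By \eqref{Equi}, the measure of the set where $p^j\mid g$ for some prime $p\le A$ is $O(2^{-j})+o(1)$. Outside these two sets, $g$ is bounded in terms of $A$ and $j$. This proves (H3).

\subsubsection{Verification of (H4)}
Let $\sum'$ denote summation over the $z=(h,l)$ with $h$ primitive and $\xi(z)\ne0$. We first show that, uniformly for $0<\varepsilon\le2C$,
\begin{equation}\label{Energy}
\sideset{}{'}\sum_{|z|_T\le\varepsilon T}|z|_T^{-2}\ll\varepsilon+o(1).
\end{equation}
At most two terms have $|z|_T<\nu_2$. They contribute $o(1)$, because $\min\{|z|_T:\xi(z)\ne0\}\to\infty$. By \eqref{BallCount}, the terms with $|z|_T\ge\nu_3$ contribute $O(\varepsilon)$. In the remaining range $\nu_2\le|z|_T<\nu_3$, the terms with $|z|_T\le X$ contribute
\begin{equation}\label{Middle}
O\big(\log(2X)/(\nu_1\nu_2)\big).
\end{equation}
This proves \eqref{Energy} unless $T$ is exceptional.

Let $T$ be exceptional. A point $z$ in the remaining range lies in the span of $z_1,z_2$, so it is determined by its component $h\in\Lambda'_\cA$. Also $|\xi(z)|\le|h|\dist(2\alpha,\cA)$, so that $|z|_T\le2\nu_1\nu_2|h|$ by \eqref{Wedge}. For the terms with $|h|\le\fh$ we may thus take $X=2(\nu_1\nu_2)^3$ in \eqref{Middle}, and they contribute $o(1)$ by \eqref{TwoMinima}. By Lemma \ref{Primitive} and \eqref{LogSmall}, the terms with $|h|>\fh$ contribute $O((\log T+\log2\fh)/\fh)=o(1)$. This establishes \eqref{Energy}.

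If \eqref{System} is soluble, then $g\mid l$, and $\xi(z)\ne0$ by (c). So $z$ is $g$ times a point counted by $\sum'$. Summing over $g$, we get
$$
\E[\sol Y\one_{Y>A}]\ll\sideset{}{'}\sum_{|z|_T\le CT,\ |h|<T/A}\frac1{|h|\,|z|_T}.
$$
Split this sum into the ranges $R|h|\le|z|_T<2R|h|$, where $R=1,2,4,\dots$ and $R\le CT$. Put $T_R=TR^{-1/(k-1)}\gg T^{1/2}$. In the range attached to $R$ we have
$$
|z|_{T_R}\le2|h|\le2\min\{R/A,C\}\,T_R.
$$
Applying \eqref{Energy} with $T_R$ in place of $T$ gives
$$
\E[\sol Y\one_{Y>A}]\ll\sum_R\frac1R\Big(\min\Big\{\frac RA,C\Big\}+o(1)\Big)\ll\frac{\log2A}A+o(1).
$$
This is (H4). The conditions of Theorem \ref{Pair} are therefore sufficient.

\subsection{The necessity aspect}

Assume now that the pair correlation of $\alpha$ is Poissonian.

\subsubsection{Conditions (b) and (c)}
Lemma \ref{Rescale} implies that
\begin{equation}\label{NoTies}
\#\big\{(m,h):T/2\le|m|\le T,\ h\ne0,\ |\lambda(m+h)-\lambda(m)|\le T^{1-k}\big\}=o(T^k).
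\end{equation}
Suppose that $h$ is primitive and that $g,l$ are integers with
$$
|h|\le\sqrt T,\qquad|l|\ll|h|,\qquad1\le g\le\frac T{2|h|},\qquad l\equiv g|h|^2\pmod2.
$$
The hyperplane $2m\cdot h=l-g|h|^2$ passes within $T/4+O(1)$ of the origin. Its integer points form a coset of a lattice of covolume $|h|$, which has a fundamental cell of diameter $O(|h|)$. So it contains $\gg T^{k-1}/|h|$ integer points with $T/2\le|m|\le T$. Each of them satisfies
$$
\lambda(m+gh)-\lambda(m)=g\,\xi(h,l).
$$

Suppose that (c) fails. Then there are a primitive $h$ and integers $g_0,l$ with $\xi(h,l)=0$ and $l\equiv g_0|h|^2\pmod2$. Summing over $g\equiv g_0\pmod2$ produces $\gg T^k$ pairs, contrary to \eqref{NoTies}.

Suppose that (b) fails. Then there are $\varepsilon>0$ and subspaces $\cA_j$, of weights $\fh_j$, such that
$$
\dist(\alpha,\cA_j)\le j^{-1}e^{-\varepsilon\fh_j}=:T^{-k}.
$$
As $j\to\infty$ we have $\log T\ge\varepsilon\fh_j/k$ and $\log2\fh_j=o(\log T)$. For primitive $h\in\Lambda'_{\cA_j}$, take the even integer $l=2h\cdot x$, where $x\in\cA_j$, and let $g$ be even. Then $|g\,\xi(h,l)|\le T^{1-k}$. By Lemma \ref{Primitive}, the left side of \eqref{NoTies} is
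$$
\gg T^k\sum_{\substack{h\in\Lambda'_{\cA_j}\text{ primitive}\\ \fh_j<|h|\le\sqrt T}}\frac1{|h|^2}\gg T^k\,\frac{\log T}{\fh_j}\gg\varepsilon T^k.
$$
This is again a contradiction.

\subsubsection{Condition (a)}
Suppose that (a) fails. Then there are arbitrarily large $q$ such that, with $T=q^{1/(k-2)}$, we have $2q\alpha\in\Z^k+y/T$ for some $y=O(1)$. We detect this with a theta sum, as used in \cite{Mar02}. Write $e(t)=e^{2\pi it}$. Fix a nonzero smooth radial $W\ge0$, compactly supported away from the origin, and a Schwartz function $\varphi\ge\one_{[-1,1]}$ whose Fourier transform has compact support. For $0<\eta<1$, put
$$
\Theta(t)=\sum_mW\Big(\frac mT\Big)e(t\lambda(m)),\qquad
\mathcal I=T^{-k}\int_\R|\Theta(T^{k-2}\tau)|^2\,\varphi\Big(\frac{\tau-1}\eta\Big)\,d\tau.
$$

Expand the square, and apply Lemma \ref{Rescale} to the off-diagonal terms, with $F(t)=\eta\,e(t)\widehat\varphi(-\eta t)$. For the pairs $m,m'$ that occur we have $W(m'/T)=W(m/T)+O_\eta(1/T)$. Hence
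$$
\lim_{T\to\infty}\mathcal I=\eta\,\widehat\varphi(0)\int W^2+\varphi(-1/\eta)\int W^2\rho\ll\eta.
$$

On the other hand, uniformly for $|t|\le1$,
$$
T^{-k}|\Theta(q+tT^{-2})|=|\Psi(t,y)|+o(1),\qquad\Psi(t,y)=\int W(x)\,e(t|x|^2-y\cdot x)\,dx.
$$
Restricting the integral $\mathcal I$ to $\tau=1+tT^{-k}$ with $|t|\le1$, we get
$$
\mathcal I\ge\int_{-1}^1|\Psi(t,y)|^2\,dt+o(1).
$$
In polar coordinates, $\Psi(\cdot,y)$ is the Fourier transform of a compactly supported function of $|x|^2$. That function is not identically zero, since the spherical mean of $e(-y\cdot x)$ vanishes only at isolated radii. So $\Psi(\cdot,y)$ is a nonzero entire function. By compactness, the last integral is bounded below by a positive constant for $y=O(1)$, and this constant does not depend on $\eta$. Taking $\eta$ small gives a contradiction. The proof of Theorem \ref{Pair} is complete.

\section{Further questions}

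\begin{prob}
Reduce the dimension in Theorem \ref{Higher}. The system \eqref{System} has about $T^{k-2r}$ solutions of size $T$, which suggests $k>2(\ell-1)$ as the natural limit of our approach.
\end{prob}

\begin{prob}
Does Theorem \ref{Higher} hold in large dimension for every badly approximable flux, or for every algebraic flux with $1,\alpha_1,\dots,\alpha_k$ linearly independent over $\Q$?
\end{prob}

\begin{prob}
Find an effective proof of Theorem \ref{Height}, and obtain a rate of convergence in Theorem \ref{Higher}.
\end{prob}

\end{document}
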